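\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bff}{\mathbf f}
\newcommand{\be}{\mathbf e}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
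\numberwithin{equation}{section}

\begin{document}

\title[Decay and self-similar asymptotics]{Global decay and self-similar asymptotics for dispersion generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long time behavior of an open set of small localized solutions of $u_t-D^{1+a}u_x+uu_x=0$ when $a>0$ is small. The nonlinearity is supercritical for scattering and inverse scattering is not available. The solutions decay exactly like $t^{-1/2}$, which is faster than the linear flow with the same data, and after rescaling they all converge to a single nonzero self-similar solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of real solutions of
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\p_tu-\p_xD^{\al}u+\frac12\p_x(u^2)=0,\qquad \al=1+a,\\[2pt]
u(x,0)=u_0(x),\qquad x\in\R,
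\end{array}\right.
\end{equation}
where $D^\al$ has symbol $|\xi|^\al$. As $a$ runs from $0$ to $1$, this family of long wave models passes from the Benjamin-Ono equation to KdV. The flow preserves
\begin{equation}\label{cons}
\int u\,dx,\qquad \int u^2\,dx,\qquad \int \Big(|D^{\al/2}u|^2-\frac13u^3\Big)dx,
\end{equation}
and it is invariant under $u\mapsto\lambda^\al u(\lambda x,\lambda^{\al+1}t)$. One expects localized solutions to split into solitary waves and decaying radiation (see \cite{Sa}). The most basic part of this picture is the decay of small solutions that emit no solitary wave. We summarize what is known.

\smallskip
\noindent\underline{$a=0$:} Ifrim and Tataru \cite{IT} proved that localized data of size $\ve$ give solutions with linear decay up to time $e^{c/\ve}$. Using integrability, Gassot, G\'erard and Miller proved soliton resolution \cite{GGM1}. For generic rational data they also showed \cite{GGM2} that in the region $|x|\lesssim t^{1/2}$ the solution is asymptotic to $t^{-1/2}(\log t)^{-1}$ times a universal profile.

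\smallskip
\noindent\underline{$0<a<1$:} Picard iteration fails in every $H^s$ \cite{MST}, but it works locally in time in weighted spaces \cite{CKS}. The problem is globally well-posed in $H^s$ for $s\ge0$ \cite{HIKK}, and the persistence of weights was determined in \cite{FLP}. Much less is known for large times. Linares, Mendez and Ponce \cite{LMP} proved local decay along a sequence of times, assuming a priori control of the $L^1$ norm. Small data scattering is known for the nonlinearities $u^ku_x$ with $k\geq4$ \cite{CLS}. For \eqref{ivp} itself we know of no result that gives uniform decay for an open set of data.

\smallskip
\noindent\underline{$a=1$:} Ifrim, Koch and Tataru \cite{IKT} obtained linear decay up to the optimal time $\ve^{-3}$. Beyond that time one relies on inverse scattering. For generic data the solution near $x=0$ follows a universal self-similar solution \cite{AS}, \cite{DVZ}.

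\smallskip
The obstacle is visible from scaling. A linear wave with integral $\ve\ne0$ has size $\ve t^{-1/(2+a)}$ near the origin, and the nonlinearity becomes important at size $t^{-(1+a)/(2+a)}$. Hence for $a>0$ the linear approximation is lost at time $|\ve|^{-(2+a)/a}$, however small $\ve$ is. We show that when $a$ is small and the integral is negative, the solution then settles on a nonlinear self-similar state. This state has size $O(a)$, which makes a perturbative analysis possible.

\begin{definition}
Let $\Sigma$ be the Hilbert space of real functions with norm $\|f\|_\Sigma^2=\|f\|_{H^3}^2+\|xf\|_{H^1}^2$, and let
\[
\mathcal B_a=\Big\{f\in\Sigma:\ \|f\|_\Sigma^2<-a^2\int f\,dx\Big\}.
\]
\end{definition}

The set $\mathcal B_a$ is an open ball of $\Sigma$ with the origin on its boundary. If $f\in\Sigma$ has negative integral, then $\ve f\in\mathcal B_a$ for all small $\ve>0$. Put
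\[
\lambda(t)=\big(1+(2+a)t\big)^{-1/(2+a)}.
\]
Our main result is the following.

\begin{theorem}\label{main}
There are $a_0,C>0$ and, for each $a\in(0,a_0]$, a continuous function $V_a\not\equiv0$ with the following property. For every $u_0\in\mathcal B_a$ the solution of \eqref{ivp} satisfies, for all $t\ge0$,
\begin{gather}
c_1(1+t)^{-1/2}\le\|u(t)\|_{L^\infty}\le Ca(1+t)^{-1/2},\label{decay}\\
\sup_{x\in\R}\ \jx^{-2/3}\big|\lambda(t)^{-\al}u(x/\lambda(t),t)-V_a(x)\big|\le C_1(1+t)^{-a/15},\label{conv}
\end{gather}
where $c_1,C_1>0$ depend on $a$ and $u_0$. The profile $V_a$ does not depend on $u_0$. It obeys $|V_a|\le Ca\jx^{a/(2\al)}$ and solves the self-similar equation
\begin{equation}\label{profile}
aV+\p_x\big(xV+D^\al V-\tfrac12V^2\big)=0
\end{equation}
in the sense of distributions. Moreover, locally uniformly in $x$,
\begin{equation}\label{limit}
\lim_{a\to0}a^{-1}V_a(x)=-4\int_0^\infty\cos\big(x\xi+\xi^2/2\big)\,d\xi.
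\end{equation}
\end{theorem}

\begin{remark}
In particular these solutions emit no solitary wave, and they decay strictly faster than the linear solutions with the same data. The smallness of $a$ is used in an essential way. We make no claim for $a_0<a<1$, or for data with positive integral.
\end{remark}

\begin{remark}
The proof shows that in the time $\tau=-\log\lambda$ a corrected and rescaled integral $m$ of the solution obeys the logistic equation $m'=am+m^2/4\pi$ up to small errors. The profile $V_a$ corresponds to the stable equilibrium $m=-4\pi a$. At $a=0$ this equation formally gives $m\sim-4\pi/\tau$, in agreement with \cite{GGM2}. Attracting self-similar profiles that are independent of the data are familiar for parabolic equations; see \cite{BK}.
\end{remark}

\begin{remark}
Several tools come from earlier work. Pointwise bounds are derived from the scaling vector field, as in the study of modified KdV \cite{HN}, \cite{HG}. At high frequencies we use normal forms \cite{Sh} and Kato smoothing \cite{K}. The splitting into a bounded normal form and a paradifferential part follows \cite{IT}, and one of our corrections is a linearized form of Tao's gauge \cite{T}. At low frequencies a spatial weight controls the Fourier transform through Sobolev's inequality in $\xi$, as in \cite{CKS}.
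\end{remark}

We use the convention $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and write $\|\cdot\|_p$ for the $L^p(\R)$ norm. Fix an even smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For real $N>0$ let $S_N$ have symbol $\chi(\xi/N)$, and let $P_N=S_N-S_{N/2}$. For a scalar function we write $f_1=S_1f$ and $f_M=P_Mf$, $M=2,4,\dots$. We set
\[
\om(\xi)=\xi|\xi|^\al,\qquad \rho(x)=\jx^{1/\al},\qquad J=x+D^\al,\qquad\sigma=\tfrac58 .
\]
We always assume $a\le1/100$. Implicit constants and constants $C$ are independent of $a$ and of the solution.

\begin{definition}
Let $\beta(K)=K^\sigma$ for $K\ge1$ and $\beta(K)=K^{\frac12-\frac1{8\al}}$ for $K\le1$. We define
\[
\|f\|_Z=\sup_{K>0}\frac{\|S_Kf\|_2}{\beta(K)},\qquad
\|f\|_{\Sigma_0}=\inf\big\{\|\jx F\|_2+\|F'\|_{H^1}:\ f=F+\p_xF'\big\}.
\]
\end{definition}

Here $F$ and $F'$ are two arbitrary functions. Note that $\|f\|_Z+\|f\|_2\lesssim\|f\|_{\Sigma_0}$. The low frequency exponent is chosen so that
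\begin{equation}\label{match}
\beta(N^{-\al})=N^{\sigma-1-a/2},\qquad N\ge1.
\end{equation}

Section \ref{pointwise} introduces self-similar variables and contains the pointwise estimates. Section \ref{linearized} treats the linearized equation at high frequencies. In Section \ref{bilinear} a bilinear conservation law is used to control the amplitude and the low frequencies. Theorem \ref{main} is proved in Section \ref{proof}. An appendix collects the bounds on bilinear multipliers.

\section{The pointwise estimates}\label{pointwise}

Until the last step of Section \ref{proof} the data are Schwartz functions, and $\ve=\|u_0\|_\Sigma$. By \cite{HIKK} and \cite[Theorem 1.1]{FLP}, the solution is then global and continuous in time with values in $H^s\cap L^2(|x|^{2r}dx)$ for all $s$ and all $0\le r<5/2+a$. By interpolation, $x^2u$ is continuous with values in every $H^s$. Write
\[
u(x,t)=\lambda^\al v(\lambda x,\tau),\qquad \lambda=\lambda(t)=e^{-\tau}.
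\]
Then $v(0)=u_0$ and $v$ solves the autonomous equation
\begin{equation}\label{veq}
v_\tau=av+\p_xY,\qquad Y=Jv-\tfrac12v^2.
\end{equation}
Its linearization is
\begin{equation}\label{zeq}
z_\tau=az+\p_x(Jz-vz).
\end{equation}
We only consider solutions of \eqref{zeq} with $\jx z$ continuous in every $H^s$. This property is propagated by standard energy estimates, and it justifies all the computations below. One such solution is $z=v_\tau$, and $\|v(0)\|_{\Sigma_0}+\|v_\tau(0)\|_{\Sigma_0}\lesssim\ve$ if $\ve\le1$.

In Sections \ref{pointwise}--\ref{bilinear} we assume that for some small $\delta>0$
\begin{equation}\label{H}
\|\rho^{-a/2}v(\tau)\|_\infty+\|v(\tau)\|_Z+\|v_\tau(\tau)\|_Z\le\delta,\qquad0\le\tau\le T.
\end{equation}
At a fixed time let
\[
\Theta(x)^2=\int\frac{v(y)^2}{\langle x-y\rangle^2}\,dy,\qquad
\delta'=\|\rho^{-a/2}\Theta\|_\infty+\|\p_xY\|_Z+\delta^2 .
\]
By \eqref{veq} and \eqref{H} we have $\delta'\lesssim\delta$.

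\begin{lemma}\label{ptlem}
We have
\begin{equation}\label{Ybd}
|Y_1|\lesssim\delta'\rho^{1/8},\qquad\|Y_M\|_2\lesssim\delta'M^{\sigma-1}\quad(M\ge2),
\end{equation}
and for every dyadic $M\ge1$
\begin{equation}\label{pt}
|v_M|\lesssim(\Theta+\delta')\,1_{\{M/8\le\rho\le8M\}}+\delta'(M+\rho)^{-3/4}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $Y_M$ follows from the definition of $Z$. The kernel of $S_1D^\al$ is $O(\langle y\rangle^{-2})$ (see the appendix), so the definition of $Y$ gives $|Y_1(0)|\lesssim\delta'$. By Bernstein's inequality, summing over dyadic $K\le1$,
\[
|Y_1(x)-Y_1(0)|\lesssim\delta'\sum_K\min(|x|,K^{-1})K^{1/2}\beta(K)\lesssim\delta'\rho^{1/8}.
\]
This proves \eqref{Ybd}. For $M=1$, \eqref{pt} follows from $|v_1|\lesssim\Theta$ and
\[
xv_1=S_1\big(Y+\tfrac12v^2-D^\al v\big)+[x,S_1]v=O(\delta'\rho^{1/8}).
\]

Let $M\ge2$ and fix $x$. Let $\varphi$ be a smooth bump of width $R$, $1\le R\lesssim M$, supported in $M/2\le|\xi|\le2M$. Suppose that $|x+|\xi|^\al|\gtrsim\Delta\gtrsim RM^a$ on its support. The kernel $\kappa$ of $\varphi(\xi)/(x+|\xi|^\al)$ satisfies $|\kappa(y)|\lesssim\Delta^{-1}R\langle Ry\rangle^{-10}$, and
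\[
(\check\varphi*v)(x)=\int\kappa(y)\big[Y(x-y)+\tfrac12v^2(x-y)+y\,v(x-y)\big]dy.
\]
Only frequencies $\sim M$ of $Y$ contribute. Therefore
\begin{equation}\label{ell}
|(\check\varphi*v)(x)|\lesssim\delta'\Delta^{-1}\big(R^{1/2}M^{\sigma-1}+\rho(x)^a\big).
\end{equation}

\noindent{\bf Case 1:} $\rho(x)\notin[M/8,8M]$.\\
We take for $\varphi$ the symbol of $P_M$, with $R=M$ and $\Delta=(M+\rho)^\al$. Then \eqref{ell} is $O(\delta'(M+\rho)^{-7/8})$.

\noindent{\bf Case 2:} $\rho(x)\in[M/8,8M]$.\\
Let $\xi_0=|x|^{1/\al}$. Split the symbol of $P_M$ smoothly into a piece with $||\xi|-\xi_0|\lesssim1$ and dyadic pieces with $||\xi|-\xi_0|\sim R\ge1$. The first piece has kernel $O(\langle y\rangle^{-10})$ and contributes $O(\Theta(x))$. For the others $\Delta=RM^a$, so \eqref{ell} is $O(\delta'R^{-1/2})$, and we sum in $R$.
\end{proof}

For each $x$ the indicator in \eqref{pt} is nonzero for boundedly many $M$, and where it is nonzero $\Theta\lesssim\delta'M^{a/2}$. This gives the following bounds.

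\begin{corollary}\label{ptcor}
For real $N\ge1$ and dyadic $M\ge1$,
\begin{gather*}
|v|\lesssim\Theta+\delta',\qquad\|S_Nv\|_\infty\lesssim\delta'N^{a/2},\\
\|v_M\|_2\lesssim\delta'M^{1/2+a},\qquad\|\jx^{-2/3}v_M\|_\infty\lesssim\delta'M^{-2/3}.
\end{gather*}
\end{corollary}

\section{The linearized estimates}\label{linearized}

We first work in the original variables on an interval $I=[0,t_0]$ with $t_0\le10$. Let $\LL=\p_t-\p_xD^\al$.

\begin{proposition}\label{high}
Let $u,\zeta\in C(I;H^\infty)$ be real solutions of $\LL u=-\frac12\p_x(u^2)$ and $\LL\zeta=-\p_x(u\zeta)$. Assume that on $I$
\[
\|S_Nu\|_\infty\le\delta N^{a/2}\quad\text{for all }N\ge1,\qquad\|\zeta\|_Z\le1,
\]
with $\delta$ small. Then for $N\ge32$ and $t\in I$,
\begin{gather}
\|P_N\zeta(t)\|_2\le\|P_N\zeta(0)\|_2+C\delta^{1/2}N^\sigma,\label{energy}\\
\|\jx^{-1}P_N\zeta\|_{L^2(\R\times I)}\lesssim N^{\sigma-1/2}.\label{kato}
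\end{gather}
\end{proposition}

We write $b(f,g)$ for the bilinear multiplier with symbol $b(\xi_1,\xi_2)$, and $\|b\|_\WW$ for the total mass of its kernel. H\"older's inequality holds for $b(f,g)$ with constant $\|b\|_\WW$. A linear multiplier is denoted by the same letter as its symbol. Let $\eta=\xi_1+\xi_2$ and
\begin{equation}\label{Om}
j=\frac{\om(\xi_1)+\om(\xi_2)}{\eta}=\int_0^1\om'(\xi_1-s\eta)\,ds,\qquad
\Omega=\om(\xi_1)+\om(\xi_2)-\om(\eta)=\eta(j-|\eta|^\al).
\end{equation}
Then
\begin{equation}\label{leib}
\LL\, b(f,g)=(i\Omega b)(f,g)+b(\LL f,g)+b(f,\LL g).
\end{equation}
We call a symbol $q$ \emph{removable at scale $N$} if it vanishes when $\xi_1\xi_2\eta=0$, is supported in $N/16\le\max|\xi_i|\le128N$, and satisfies $|\p^\gamma q|\lesssim_\gamma N^{1-|\gamma|}$. By Lemma \ref{mult}, such a symbol has $\|q/\Omega\|_\WW\lesssim N^{-\al}$.

To treat $u$ and $\zeta$ together we use pairs $\bff=(f,\dot f)$; the dot is only a label. Linear operators act on each component, and
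\[
b(\bff,\bg)=\big(b(f,g),\ b(\dot f,g)+b(f,\dot g)\big),
\]
which for $b=1$ defines a commutative and associative product. The norm
\[
|\bff|_N=\|f\|_{L^\infty_IL^\infty_x}+\delta N^{a/2-\sigma}\|\dot f\|_{L^\infty_IL^2_x}
\]
satisfies $|b(\bff,\bg)|_N\le\|b\|_\WW|\bff|_N|\bg|_N$, and $|\bff|_N\le(M/N)^{\sigma-a/2}|\bff|_M$ for $N\le M$. For $\bu=(u,\zeta)$ we have
\[
\LL\bu=-\tfrac12\p_x(\bu^2),\qquad|S_N\bu|_N\lesssim\delta N^{a/2}.
\]
The first lemma eliminates the effect of the frequencies $\gg N$ on the frequencies $\lesssim N$.

\begin{lemma}\label{eff}
For every $N\ge1$ there is a pair $\bw_N$ with spectrum in $[-2N,2N]$ such that
\begin{gather*}
|\bw_N-S_N\bu|_N\lesssim\delta^{3/2}N^{-1},\qquad
\LL\bw_N=-\tfrac12S_N\p_x(S_{16N}\bu)^2+\be_N,\\
|S_K\be_N|_N\lesssim\delta^2\big(KN^{a/2-1}+N^{-1}\big)\quad\text{for all }K>0.
\end{gather*}
In particular $|\bw_N|_N\lesssim\delta N^{a/2}$, $|\be_N|_N\lesssim\delta^2N^{a/2}$ and $|\LL\bw_N|_N\lesssim\delta^2N^\al$.
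\end{lemma}

Its proof is an induction on scales, which uses the next lemma.

\begin{lemma}\label{rem}
Let $q$ be removable at scale $N\geq1$, and suppose that Lemma \ref{eff} holds at scale $128N$. Then
\[
q(\bu,\bu)=\LL\bg+\bff,\qquad|\bg|_N\lesssim\delta^2N^{-1},\qquad|\bff|_N\lesssim\delta^{5/2}N^{a/2}.
\]
If $H$ is a linear multiplier with bounded symbol, then also
\[
q(u,H\zeta)=\LL g+f,\qquad\|g\|_2\lesssim\delta N^{\sigma-1-a/2},\qquad\|f\|_2\lesssim\delta N^\sigma.
\]
The spectra of $\bg$ and $g$ lie in the set of values of $\eta$ on the support of $q$.
\end{lemma}

\begin{proof}
Let $b=q/(i\Omega)$ and $\bw=(w,\dot w)=\bw_{128N}$. Take $\bg=b(\bw,\bw)$. By \eqref{leib},
\[
\bff=\big[q(\bu,\bu)-q(\bw,\bw)\big]-b(\LL\bw,\bw)-b(\bw,\LL\bw).
\]
The bracket has size $N\cdot\delta N^{a/2}\cdot\delta^{3/2}N^{-1}$, and the other terms have size $N^{-\al}\cdot\delta^2N^\al\cdot\delta N^{a/2}$. For the second statement take $g=b(w,H\dot w)$ and argue in the same way, with the second entry in $L^2$.
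\end{proof}

\begin{proof}[Proof of Lemma \ref{eff}]
For real $M\ge1$ let $\mathbf F_M=\frac12S_{M/8}\p_x[(S_{2M}\bu)^2-(S_M\bu)^2]$. We claim that
\begin{equation}\label{claim}
\begin{gathered}
\mathbf F_M=\LL\bg_M+\bff_M,\qquad|\bg_M|_M\le\delta^{3/2}M^{-1},\\
|S_K\bff_M|_M\le\delta^2\big(KM^{a/2-1}+M^{-1}\big)\quad\text{for all }K>0.
\end{gathered}
\end{equation}
If \eqref{claim} holds for $M=16N,32N,\dots$, then the lemma holds at scale $N$ with
\[
\bw_N=S_N\Big(\bu+\sum_M\bg_M\Big),\qquad\be_N=-S_N\sum_M\bff_M.
\]
Indeed the $S_N\mathbf F_M$ telescope, and the sums converge geometrically in $|\cdot|_N$ because $\sigma<1$.

Since $\bu$ is smooth, \eqref{claim} holds with $\bg_M=0$ for all sufficiently large $M$. It is thus enough to prove it at scale $M$, assuming it at all scales $\ge2M$. Below, sizes are measured in $|\cdot|_M$. We write $\equiv$ for equality modulo terms
\[
\p_x\bh_1+M^{-a}D^\al\bh_2+\bh_3,\qquad|\bh_1|_M+|\bh_2|_M\lesssim\delta^{5/2}M^{a/2-1},\quad|\bh_3|_M\lesssim\delta^{5/2}M^{-1},
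\]
where the $\bh_i$ have spectrum in $|\xi|\lesssim M$. For small $\delta$ such terms can be put in $\bff_M$.

\noindent{\bf Step 1:} the quadratic term.\\
We have $\mathbf F_M=q(\bu,\bu)$, where $q=i\eta\chi(8\eta/M)q_0$ and
\[
q_0=\tfrac12\big[\chi(\xi_1/2M)\chi(\xi_2/2M)-\chi(\xi_1/M)\chi(\xi_2/M)\big].
\]
On the support of $q$ we have $|\eta|\le M/4$ and $3M/4\le|\xi_i|\le4M$. So $q$ is symmetric and removable. Let $b=q/(i\Omega)$, $\bw=\bw_{4M}$ and $\bU=S_{64M}\bu$. Since $q$ contains the factor $\eta$, we have $q(\bu,\bu)\equiv q(\bw,\bw)$. By \eqref{leib} and the equation for $\bw$,
\begin{equation}\label{st1}
\mathbf F_M\equiv\LL\, b(\bw,\bw)-2b(\bw,\LL\bw)\equiv\LL\, b(\bw,\bw)+b\big(\bU,\p_x(\bU^2)\big).
\end{equation}
The terms dropped in the last step are $2b(\bw,\be_{4M})$ and $b(\bw-\bU,\p_x(\bU^2))$. Both are $O(\delta^{5/2}M^{-1})$.

\noindent{\bf Step 2:} expansion in $\eta$.\\
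On the support of $q$ the symbol $j$ is smooth and $j\sim M^\al$. By \eqref{Om}, $b=\chi(8\eta/M)q_0/j+|\eta|^\al b/j$. Expanding the smooth symbol $q_0/j$ at $\eta=0$ gives
\[
b=\chi(8\eta/M)p(\xi_1)+\eta b_1+|\eta|^\al b_2,\qquad\|b_1\|_\WW\lesssim M^{-\al-1},\quad\|b_2\|_\WW\lesssim M^{-2\al}.
\]
Here $p(\xi)=q_0(\xi,-\xi)/\om'(\xi)$ is an even bump of height $M^{-\al}$ supported in $M\le|\xi|\le4M$. The terms with $b_1$ and $b_2$ are $\equiv0$. Hence
\begin{equation}\label{st2}
b\big(\bU,\p_x(\bU^2)\big)\equiv S_{M/8}\big(p\bU\cdot\p_x(\bU^2)\big)\equiv-S_{M/8}\big(\bU^2\,p\bU_x\big).
\end{equation}

\noindent{\bf Step 3:} the cubic term.\\
Let $\mathbf R=2\bU\,p\bU_x-p\,\p_x(\bU^2)$, so that $|\mathbf R|_M\lesssim\delta^2$. Since $\xi p(\xi)$ is odd,
\[
\xi_1p(\xi_1)+\xi_2p(\xi_2)=\eta\int_0^1(\xi p)'(\xi_1-s\eta)\,ds,
\]
and the integral has $\WW$ norm $O(M^{-\al})$. It follows that $\bU\,p\,\p_x(\bU^2)\equiv-\bU^2p\bU_x$, and so
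\begin{equation}\label{st3}
\bU\mathbf R\equiv3\bU^2\,p\bU_x.
\end{equation}
As a quadratic form in $\bu$, $\mathbf R$ has symbol
\[
i\big[\xi_1p(\xi_1)+\xi_2p(\xi_2)-\eta p(\eta)\big]\chi(\xi_1/64M)\chi(\xi_2/64M),
\]
which is $M^{-\al}$ times a removable symbol. By Lemma \ref{rem}, $\mathbf R=\LL\bh+O(\delta^{5/2}M^{a/2-\al})$ with $|\bh|_M\lesssim\delta^2M^{-1-\al}$. With $\bW=\bw_{64M}$ we obtain
\begin{equation}\label{st4}
\bU\mathbf R\equiv\bW\LL\bh=\LL(\bW\bh)-\bh\,\LL\bW-\p_x\big[(\Omega/\eta)(\bW,\bh)\big]\equiv\LL(\bW\bh).
\end{equation}
In the last step we used $|\bh\LL\bW|_M\lesssim\delta^4M^{-1}$ and Lemma \ref{mult}(a).

By \eqref{st1}--\eqref{st4}, $\mathbf F_M\equiv\LL\bg_M$ with $\bg_M=b(\bw,\bw)-\frac13S_{M/8}(\bW\bh)$. Since $|\bg_M|_M\lesssim\delta^2M^{-1}$, this proves \eqref{claim} for small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Let $\varphi$ and $\ell$ be the symbols of $P_N$ and $S_{N/32}$. Put
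\[
(w,\dot w)=\bw_{2N},\qquad(U,\dot U)=S_{32N}\bu,\qquad\TT=(\ell u)\p_x+\tfrac12\ell u_x.
\]
The operator $\TT$ is antisymmetric. On functions with spectrum in $|\xi|\lesssim N$ it has norm $O(\delta N^{1+a/2})$ in $L^2$ and in $L^\infty$. Hence Lemma \ref{rem} remains true with $\LL+\TT$ in place of $\LL$. We shall modify $P_N\zeta$ so that $\LL+\TT$ applied to it is $O(\delta N^\sigma)$ in $L^2$.

\noindent{\bf Step 1:} a correction of $u$.\\
Let $p(\xi)=-i\xi\varphi(\xi)/\om'(\xi)$, which has size $N^{-a}$. By Lemma \ref{eff},
\[
(\LL+\TT)pw=-\tfrac12p\,\p_x(U^2)+\TT pu+O_{L^\infty}(\delta N^{-a/2}).
\]
The symmetrized symbol of the two quadratic terms is supported in $N/4\le|\eta|\le3N$. At $\xi_1=0$ it equals $-\frac i2\xi_2p(\xi_2)+\frac i2\xi_2p(\xi_2)=0$. So it is $N^{-a}$ times a removable symbol. Lemma \ref{rem} provides a function $X$ with spectrum in $N/4\le|\xi|\le3N$ such that
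\begin{equation}\label{X}
\|X-pu\|_\infty\lesssim\delta N^{-\al},\qquad\|X\|_\infty+\|(\LL+\TT)X\|_\infty\lesssim\delta N^{-a/2}.
\end{equation}

\noindent{\bf Step 2:} a primitive of $\zeta$.\\
Let $\Phi=\p_x^{-1}(\ell-S_{N^{-\al}})\dot w$. By Lemma \ref{eff} and \eqref{match}, $\|S_K\dot w\|_2\lesssim\beta(K)$ for $K\ge N^{-\al}$. The second component of $\be_{2N}$ satisfies $\|S_K\dot e\|_2\lesssim\delta(KN^{\sigma-1}+N^{\sigma-1-a/2})$, and $\|U\dot U\|_2\lesssim\delta N^{\sigma+a/2}$. Summing over dyadic $K$ between $N^{-\al}$ and $N$, we find
\begin{equation}\label{Phi}
\begin{gathered}
\|\Phi\|_2\lesssim N^{\sigma+a/2},\qquad\|\Phi\|_\infty\lesssim N^{\sigma-1/2},\qquad\|\LL\Phi\|_2\lesssim\delta N^{\sigma+a/2},\\
\|\Phi_x\|_2\lesssim N^\sigma,\qquad\|\Phi_x-\ell\zeta\|_2\lesssim N^{\sigma-1-a/2}.
\end{gathered}
\end{equation}
By \eqref{leib}, \eqref{X}, \eqref{Phi} and Lemma \ref{mult}(a),
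\begin{align*}
(\LL+\TT)(X\Phi)&=\Phi\,(\LL+\TT)X+X\big(\LL\Phi+(\ell u)\Phi_x\big)+(\Omega/\xi_2)(X,\Phi_x)\\
&=(\Omega/\xi_2)(pu,\ell\zeta)+O_{L^2}(\delta N^\sigma).
\end{align*}

\noindent{\bf Step 3:} the modified unknown.\\
By Lemma \ref{eff}, $(\LL+\TT)P_N\dot w=-P_N\p_x(U\dot U)+\TT P_N\zeta+O_{L^2}(\delta N^\sigma)$. We add this to the previous identity and use $\Omega/\xi_2=|\xi_2|^\al-\int_0^1\om'(\xi_1+s\xi_2)ds$. The result is
\[
(\LL+\TT)(P_N\dot w+X\Phi)=q(u,\zeta)+pu\cdot D^\al\ell\zeta+O_{L^2}(\delta N^\sigma),
\]
where
\begin{align*}
q={}&-i\eta\varphi(\eta)\chi(\xi_1/32N)\chi(\xi_2/32N)+i\ell(\xi_1)(\xi_2+\xi_1/2)\varphi(\xi_2)\\
&-p(\xi_1)\ell(\xi_2)\int_0^1\om'(\xi_1+s\xi_2)\,ds.
\end{align*}
This symbol is smooth and supported in $N/4\le|\eta|\le3N$. At $\xi_1=0$ the first two terms cancel and the third vanishes. At $\xi_2=0$ the first and third cancel and the second vanishes. So $q$ is removable. Also $pu\cdot D^\al\ell\zeta=\tilde q(u,H\zeta)$, where $\tilde q=iN^ap(\xi_1)\xi_2\ell(\xi_2)$ is removable and $H=N^{-a}D^\al\p_x^{-1}S_N$ has bounded symbol.

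Lemma \ref{rem} now gives a real function $y=P_N\dot w+X\Phi-g$ with spectrum in $|\xi|\sim N$ such that
\begin{gather*}
\|(\LL+\TT)y\|_2\lesssim\delta N^\sigma,\qquad\|y-P_N\zeta\|_2\lesssim\delta^{1/2}N^\sigma,\\
\|\jx^{-1}(y-P_N\zeta)\|_2\lesssim N^{\sigma-1/2}.
\end{gather*}
For the last bound $X\Phi$ is estimated in $L^\infty$. The $L^2$ energy estimate for $y$ gives \eqref{energy}.

\noindent{\bf Step 4:} local smoothing.\\
We have $2yD^\al y_x=\p_xj(y,y)$ and $2y\TT y=\p_x((\ell u)y^2)$. Thus
\[
\frac d{dt}\int y^2\arctan x\,dx=-\int\jx^{-2}j(y,y)\,dx+O(N^{2\sigma+a/2}).
\]
For $|\xi_i|\sim N$ we have $j=(\al+1)|\xi_1\xi_2|^{\al/2}+O(N^a|\eta|)$, and the Fourier transform of $\jx^{-2}$ is $\pi e^{-|\eta|}$. Integrating in time gives $\|\jx^{-1}D^{\al/2}y\|_{L^2(\R\times I)}^2\lesssim N^{2\sigma+a}$. Smooth multipliers localized at $|\xi|\sim N$ are uniformly bounded on $L^2(\jx^{-2}dx)$, so \eqref{kato} follows.
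\end{proof}

We return to self-similar variables. For a function $f$ of time let
\[
f^*(\tau)=\sup_{0\le s\le\tau}e^{-(\tau-s)/16}|f(s)|,
\]
and note that $f^{**}=f^*$. We set
\[
\ZZ=(\|z\|_Z)^*,\qquad k(\tau)=\delta+\sum_{M\ge1}M^\sigma\|\jx^{-1}Y_M(\tau)\|_2.
\]

\begin{corollary}\label{highcor}
Assume \eqref{H}. Every solution of \eqref{zeq} satisfies, on $[0,T]$,
\begin{equation}\label{Zhigh}
\ZZ\lesssim e^{-\tau/16}\|z(0)\|_Z+\Big(\sup_{K\le32}\frac{\|S_Kz\|_2}{\beta(K)}\Big)^*+\delta^{1/2}\ZZ.
\end{equation}
Moreover, for every interval $I\subset[0,T]$ of length at most $1$,
\begin{equation}\label{kint}
\int_Ik(\tau)\,d\tau\lesssim\delta.
\end{equation}
\end{corollary}

\begin{proof}
Since \eqref{veq} is autonomous, we may return to the original variables starting from any time $\tau$. Proposition \ref{high} applies by Corollary \ref{ptcor}. Let $\mathcal N(N,\tau)=N^{-\sigma}\|P_Nz(\tau)\|_2$. For $N\ge32$ and $0\le h\le1$, \eqref{energy} becomes
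\[
\mathcal N(e^hN,\tau+h)\le e^{(a+1/2-\sigma)h}\mathcal N(N,\tau)+C\delta^{1/2}\ZZ(\tau+h).
\]
Here $a+1/2-\sigma\le-1/9$. We iterate backwards until the frequency reaches $32$ or the time reaches $0$. Summing over dyadic frequencies gives \eqref{Zhigh}.

Next apply \eqref{kato} to $z=v_\tau$, for boundedly many $N\sim M$. For $M\ge2^9$ this gives $\|\jx^{-1}P_Mv_\tau\|_{L^2(\R\times I)}\lesssim\delta M^{\sigma-1/2}$. Since $\p_xY=v_\tau-av$ and $\|\jx^{-1}v_M\|_2\lesssim\delta$, we get $\|\jx^{-1}Y_M\|_{L^2(\R\times I)}\lesssim\delta M^{\sigma-3/2}$. For smaller $M$ we use \eqref{Ybd}. Now \eqref{kint} follows because $2\sigma<3/2$.
\end{proof}

\section{The bilinear estimates}\label{bilinear}

In this section either $z$ solves \eqref{zeq} and $c=1$, or $z=v$ and $c=1/2$. In both cases, with $E=vz$,
\begin{equation}\label{both}
z_\tau=az+\p_xJz-cE_x.
\end{equation}
We use the identities
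\begin{gather*}
z(xv)_x+v(xz)_x=E+(xE)_x,\qquad vD^\al z_x+zD^\al v_x=\p_xj(v,z),\\
j(v,z)=(\al+1)z\big(Y+\tfrac12v^2-xv\big)+\tilde j(v,z),\qquad\tilde j=j-\om'(\xi_1).
\end{gather*}
They give the exact conservation law
\begin{equation}\label{law}
E_\tau=aE-\al xE_x+r_x,\qquad r=(\al+1)zY+\tilde j(v,z)+c'v^2z,
\end{equation}
where $c'=a/2$ in the first case and $c'=a/2+1/3$ in the second.

\begin{lemma}\label{prod}
For dyadic $n\ge1$,
\begin{gather}
\|\jx^{-2/3}S_nE\|_2\le C_n\delta\|z\|_Z,\qquad\|\jx^{-1}S_nr\|_2\le C_nk\|z\|_Z,\label{Er}\\
\big\|\jx^{-2/3}S_1\big((v-S_nv)z\big)\big\|_2\lesssim\delta n^{-1/24}\|z\|_Z.\label{tail}
\end{gather}
If $z=v$, then in addition
\begin{equation}\label{rv}
\|\jx^{-2/3}S_nr\|_2\le C_n\delta^2.
\end{equation}
\end{lemma}

\begin{proof}
If $f$ has spectrum in $|\xi|\lesssim M$, then $S_n(fz)=S_n(fS_{C_nM}z)$. Since the kernel of $S_n$ is a Schwartz function, for $0\le s\le1$ we get
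\begin{equation}\label{basic}
\|\jx^{-s}S_n(fz)\|_2\le C_nM^\sigma\|z\|_Z\min\big(\|\jx^{-s}f\|_2,\|\jx^{-s}f\|_\infty\big).
\end{equation}
Take $s=2/3$ and $f=v_M$. By Corollary \ref{ptcor} the right side is at most $C_n\delta M^{-1/24}\|z\|_Z$. This gives the bound on $E$ and \eqref{tail}.

For $v^2z$ we write $v^2=v_1^2+\sum_{M\ge2}v_M(S_Mv+S_{M/2}v)$. For $\tilde j(v_M,z)$ we use Lemma \ref{mult}(c). In each case the same argument loses at most a factor $M^a$, and the sum over $M$ still converges with the weight $\jx^{-2/3}$. For $zY$ we apply \eqref{basic} with $s=1$ and $f=Y_M$. This proves \eqref{Er}.

If $z=v$, we use \eqref{Ybd} instead. It gives $\|Y-Y_1\|_2\lesssim\delta$ and $|vY_1|\lesssim\delta^2\jx^{1/8+a/2}$. Hence $\|\jx^{-2/3}vY\|_2\lesssim\delta^2$, which proves \eqref{rv}.
\end{proof}

The first consequence of \eqref{law} is that the amplitude of $v$ is controlled by its values near the origin.

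\begin{proposition}\label{amp}
For $A\ge1$ and $\tau\le T$,
\[
\Theta(x,\tau)^2\lesssim\min(\rho(x),e^\tau)^a\Big(\ve^2+\delta^2A^{-1/12}+\sup_{s\le T,\ |y|\le A}|S_1(v^2)(y,s)|\Big).
\]
\end{proposition}

\begin{proof}
Take $z=v$ and let $Q=S_1E$. Since $E_\tau=2vv_\tau$, \eqref{law} reads $\al xE_x=aE+r_x-2vv_\tau$. Apply $S_1$ and use \eqref{rv} together with \eqref{Er} for $v$ and $v_\tau$. The commutator $[S_1,x]E_x$ is $O(\delta^2\rho^a)$, and so is $Q_x$. We obtain $\|\jx^{1/3}Q_x\|_2\lesssim\delta^2$. By Cauchy-Schwarz,
\begin{equation}\label{holder}
|Q(y)-Q(x)|\lesssim\delta^2|y-x|^{1/2}\jx^{-1/3}.
\end{equation}

Fix a Schwartz function $\psi\ge0$ with $\hat\psi$ supported in $[-1,1]$, $\psi(0)=1$, and $\psi\ge1/2$ on $[-1,1]$. Given $|x|\ge1$, let $\Psi_0(y)$ be the multiple of $\psi((y-x)/|x|^{1/2})$ with integral $1$. Let $\Psi_h(y)=e^{-\al h}\Psi_0(e^{-\al h}y)$. By \eqref{law} and \eqref{rv}, for $0\le h\le1$,
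\[
\Big|\frac d{dh}\Big(e^{-ah}\int Q(\tau+h)\Psi_h\Big)\Big|\le\Big|\int S_1r\,\p_y\Psi_h\Big|\lesssim\delta^2|x|^{2/3-3/4}.
\]
By \eqref{holder}, $\int Q\Psi_h$ differs from $Q(e^{\al h}x)$ by $O(\delta^2|x|^{1/4-1/3})$. Therefore
\[
\big|e^{-ah}Q(e^{\al h}x,\tau+h)-Q(x,\tau)\big|\lesssim\delta^2|x|^{-1/12}.
\]
Summing a geometric series extends this to all $0\le h\le T-\tau$.

Starting from a point with $|x|\ge A$, follow this curve backwards until $|x|=A$ or $\tau=0$. The elapsed time $h$ satisfies $e^h\le\min(\rho(x),e^\tau)$, and $|Q(\cdot,0)|\lesssim\ve^2$. This proves the stated bound for $|Q|$. It passes to $\Theta^2$ because $\int_{|y-x|\le1}v^2\le2\int\psi(y-x)Q(y)\,dy$.
\end{proof}

The second consequence concerns the low frequencies. Fix $A\ge1$ and a dyadic $n\ge32$. From now on $C_*$ denotes constants that depend only on $A$ and $n$. With $\psi$ as above, let
\[
\psi_A(x)=\psi(x/A),\qquad\phi(x)=\frac{\psi_A(x)-1}{(\al+1)x}.
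\]
Both functions have spectrum in $[-1,1]$. Also $|\phi|\lesssim(A+|x|)^{-1}$ and $|\phi'|\lesssim(A+|x|)^{-2}$. We define the corrected integrals
\[
\mu(\tau)=\int(z+c\phi E)\,dx,\qquad m(\tau)=\int\big(v+\tfrac12\phi v^2\big)dx.
\]
Thus $\mu=m$ when $z=v$, and $\mu=m'$ when $z=v_\tau$. Finally let $G_a$ be given by $\hat G_a=e^{i\om/(\al+1)}$, so that $JG_a=0$, and let $d=\|z(0)\|_{\Sigma_0}$.

In the next two propositions, if $z=v$, each of $k$, $\|z\|_Z$ and $\ZZ$ is to be read as $\delta$. This is permitted by \eqref{H} and \eqref{rv}.

\begin{proposition}\label{low}
For $0<K\le4n$ and $\tau\le T$,
\[
\|S_K(z-\mu G_a)\|_2\le C_*\beta(K)\big(e^{-\tau/16}d+\delta\ZZ\big).
\]
\end{proposition}

\begin{proof}
Let $\tilde z=z+c\phi E$. By \eqref{law} and the choice of $\phi$,
\[
(\p_\tau-a-\p_xJ)(\phi E)=(1-\psi_A)E_x-\frac{\psi_A'}{\al+1}E+\phi r_x-\p_xD^\al(\phi E).
\]
Combining this with \eqref{both}, we get $(\p_\tau-a-\p_xJ)\tilde z=F$, where
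\begin{equation}\label{F}
F=c\Big(\frac\al{\al+1}\psi_A'E-\phi'r\Big)+c\,\p_x\big(\phi r-\psi_AE-D^\al(\phi E)\big).
\end{equation}
In $S_{8n}F$ we may replace $E$ and $r$ by $S_{32n}E$ and $S_{32n}r$. Hence Lemma \ref{prod} gives $\|S_{8n}F\|_{\Sigma_0}\le C_*k\|z\|_Z$. Also $\|\tilde z(0)\|_{\Sigma_0}\lesssim d$.

Sobolev's inequality in $\xi$ gives $|\hat f(\xi)-\hat f(0)|\lesssim|\xi|^{1/2}\|xf\|_2$. Together with $|\hat G_a-1|\le|\xi|^{\al+1}$, this shows that for integrable $f$
\begin{equation}\label{sob}
\big\|\hat f/\hat G_a-\hat f(0)\big\|_{L^2(|\xi|\le K)}\le C_*K\|f\|_{\Sigma_0},\qquad K\le8n.
\end{equation}
Let $h=\hat{\tilde z}/\hat G_a-\mu$ and $R=\hat F/\hat G_a-\hat F(0)$. Then $h_\tau=ah-\xi h_\xi+R$, so
\[
h(\xi,\tau)=e^{a\tau}h(e^{-\tau}\xi,0)+\int_0^\tau e^{a(\tau-s)}R(e^{s-\tau}\xi,s)\,ds.
\]
By \eqref{sob} and \eqref{kint},
\begin{align*}
\|S_K(\tilde z-\mu G_a)\|_2&\le C_*K\Big(e^{(a-1/2)\tau}d+\int_0^\tau e^{(a-1/2)(\tau-s)}k\|z\|_Z\,ds\Big)\\
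&\le C_*K\big(e^{-\tau/16}d+\delta\ZZ\big).
\end{align*}

It remains to estimate $S_K(\phi E)=\sum_MS_K(\phi v_MS_{C_*M}z)$. We split $\phi v_M$ according to \eqref{pt}. The part where $M/8\le\rho\le8M$ is $O(\delta M^{-1-a/2})$ in $L^\infty$ and $O(\delta M^{-1/2})$ in $L^2$. The rest is $O(\delta M^{-3/4})$ in $L^2$. Since $\|S_K\|_{L^1\to L^2}\lesssim K^{1/2}$,
\[
\|S_K(\phi E)\|_2\le C_*\delta\|z\|_Z\sum_M\Big[\min\big(M^{\sigma-1-a/2},K^{1/2}M^{\sigma-1/2}\big)+K^{1/2}M^{\sigma-3/4}\Big].
\]
The two entries of the minimum agree when $K=M^{-\al}$. By \eqref{match} the sum is $O(\beta(K))$.
\end{proof}

As $a\to0$, $S_nG_a$ converges uniformly to $S_nG_0$, where
\begin{equation}\label{G0}
G_0(x)=\frac1\pi\int_0^\infty\cos\big(x\xi+\xi^2/2\big)\,d\xi=\frac1\pi\operatorname{Re}\Big(e^{-ix^2/2}\int_x^\infty e^{is^2/2}ds\Big).
\end{equation}
The function $G_0$ is bounded and continuous. In particular $\|S_nG_a\|_\infty\le C$ if $a$ is small in terms of $n$.

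\begin{proposition}\label{ode}
Let $\theta>0$. If $A$ is large in terms of $\theta$, $n$ is large in terms of $\theta$ and $A$, and $a$ is small in terms of all three, then on $[0,T]$
\begin{align*}
\Big|\mu'-a\mu-\frac c{2\pi}m\mu\Big|\le{}&\theta\big(k\|z\|_Z+|m\mu|\big)\\
&+C_*(\ve+\delta^2)\|z\|_Z+C_*|m|\big(e^{-\tau/16}d+\delta\ZZ\big).
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{F},
\[
\mu'-a\mu=\frac{c\al}{\al+1}\int\psi_A'\,vz-c\int\phi'\,S_1r.
\]
By Lemma \ref{prod} the last integral is $O(A^{-1/2}k\|z\|_Z)$. In the first integral, \eqref{tail} allows us to replace $v$ by $S_nv$ with an error $O(A^{1/6}n^{-1/24}\delta\|z\|_Z)$. After that, $z$ can be replaced by $S_{4n}z$ with no error. Next we use Proposition \ref{low} to replace $S_nv$ by $mS_nG_a$, and then $S_{4n}z$ by $\mu S_{4n}G_a$. This produces the two terms with $C_*$. What is left is $c\,\Gamma m\mu$, where
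\[
\Gamma=\frac\al{\al+1}\int\psi_A'\,S_nG_a\,S_{4n}G_a\,dx.
\]
Letting $a\to0$ and then $n\to\infty$, we have $\Gamma\to\frac12\int\psi'(y)G_0(Ay)^2dy$. By \eqref{G0}, $G_0(x)\to0$ as $x\to+\infty$, and $G_0(x)^2=\pi^{-1}(1+\sin x^2)+o(1)$ as $x\to-\infty$. So as $A\to\infty$ the last expression tends to $\psi(0)/2\pi=1/2\pi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Fix a small $\theta>0$. Choose $A$ and $n$ as in Proposition \ref{ode}, and so that $A^{-1/24}\le\theta$ and $(A/n)^{2/3}\le\theta$. The constants $C$ do not depend on $\theta$, $A$ or $n$. We take $a$ small in terms of $\theta$ and of all the constants $C_*$.

Let $u_0\in\mathcal B_a$ be a Schwartz function. Since $|\int u_0|\lesssim\ve$ and $m(0)=\int u_0+O(\ve^2)$, we have
\begin{equation}\label{data}
\ve\lesssim a^2,\qquad -C\ve\le m(0)\le\frac12\int u_0\,dx\le-\frac{\ve^2}{2a^2}.
\end{equation}
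Define the continuous functions $\bar m(T)=\sup_{\tau\le T}|m(\tau)|$ and
\[
\delta(T)=\ve+\bar m(T)+\sup_{\tau\le T}\big(\|\rho^{-a/2}v\|_\infty+\|v\|_Z+\|v_\tau\|_Z\big).
\]
Then $\delta(0)\lesssim a^2$. In the first three steps we assume that $\delta=\delta(T)\le a^{1/2}$, and we prove that $\delta(T)\le Ca$.

\smallskip
\noindent{\bf Step 1:} the linearized flow is controlled by $\mu$.\\
Let $z$ solve \eqref{zeq}. We insert Proposition \ref{low} in \eqref{Zhigh} and use $\|S_KG_a\|_2\lesssim K^{1/2}\le\beta(K)$. The terms $(C\delta^{1/2}+C_*\delta)\ZZ$ can be absorbed on the left. Thus
\begin{equation}\label{Zmu}
\ZZ(\tau)\le C\mu^*(\tau)+C_*e^{-\tau/16}d.
\end{equation}
For $z=v_\tau$ we have $d\lesssim\ve$ and $\mu=m'$. Proposition \ref{ode} with $z=v$ gives $|m'|\le a\delta+C_*\delta^2$. Therefore
\begin{equation}\label{nu}
\|v_\tau\|_Z+\|\p_xY\|_Z\le\nu,\qquad\nu=C_*(\ve+a\delta+\delta^2).
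\end{equation}
We allow the constant in $\nu$ to increase from line to line.

\smallskip
\noindent{\bf Step 2:} the solution is controlled by $m$.\\
By Proposition \ref{low} with $z=v$, Bernstein's inequality and Corollary \ref{ptcor},
\begin{equation}\label{front}
|v-mS_nG_a|\le\nu+C\delta\big(\jx/n\big)^{2/3}.
\end{equation}
Hence $|S_1(v^2)|\lesssim(\bar m+\nu+\theta\delta)^2$ on $|x|\le A$. Proposition \ref{amp} and \eqref{nu} then give $\delta'\lesssim\bar m+\nu+\theta\delta$. By Corollary \ref{ptcor} the same bound holds for $\|\rho^{-a/2}v\|_\infty$ and for $M^{-\sigma}\|v_M\|_2$. By Proposition \ref{low} it also holds for $\|S_Kv\|_2/\beta(K)$ when $K\le1$. Altogether $\delta\le C(\bar m+\nu+\theta\delta)$. Since $\theta$ and $C_*(a+\delta)$ are small,
\begin{equation}\label{deltam}
\delta(T)\le C\bar m(T)+C_*\ve.
\end{equation}

\smallskip
\noindent{\bf Step 3:} the logistic equation.\\
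Apply Proposition \ref{ode} with $z=v$, and \eqref{deltam}, on each interval $[0,\tau]$. We obtain
\[
\Big|m'-am-\frac{m^2}{4\pi}\Big|\le2\theta\delta^2+C_*(\ve\delta+\delta^3)\le C\theta\,\bar m(\tau)^2+C_*\ve^2.
\]
Let $g=-m/(4\pi a)$ and $\bar g=\bar m/(4\pi a)$. By \eqref{data}, $0<g(0)\lesssim a$ and $\ve^2\le8\pi a^3g(0)$. So there is an absolute constant $C_0$ such that
\[
|g'-ag(1-g)|\le C_0\theta a\,\bar g\qquad\text{as long as }\bar g\le2.
\]
Put $\theta'=4C_0\theta$, and assume $\theta'\le1/4$. Whenever $g=\bar g\le1-\theta'$ we have $g'\ge3C_0\theta ag$. Hence $g$ increases at least at this exponential rate until it reaches $1-\theta'$. If $\bar g\le2$, then $g'>0$ at $g=1-\theta'$ and $g'<0$ at $g=1+\theta'$. So $g$ cannot leave $[1-\theta',1+\theta']$ afterwards.

In particular $\bar g\le5/4$, and \eqref{deltam} gives $\delta(T)\le Ca$. By continuity this bound holds for all $T$, and we now take $\delta=Ca$. Moreover
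\begin{equation}\label{trap}
|g(\tau)-1|\le\theta'\qquad\text{for }\ \tau\ge\tau_1:=\frac{\log(1/g(0))}{3C_0\theta a}.
\end{equation}

\smallskip
\noindent{\bf Step 4:} decay of the linearized flow.\\
Let $z$ solve \eqref{zeq}. We write $C_1$ for constants that depend only on $a$ and on a lower bound for $|\int u_0|$. By \eqref{data}, $\tau_1\le C_1$. Proposition \ref{ode} and \eqref{Zmu} give $|\mu'|\le C_*k(\mu^*+d)$. By \eqref{kint} and Gronwall's inequality, $|\mu|\le C_1d$ on $[0,\tau_1]$.

For $\tau\ge\tau_1$, \eqref{trap} gives $a+m/2\pi=-a+O(\theta a)$. The same two estimates now yield
\[
|\mu'+a\mu|\le C\theta k\mu^*+C_*k\,e^{-\tau/16}d.
\]
Let $B(T)=\sup_{\tau\le T}e^{a\tau/2}|\mu(\tau)|$, so that $\mu^*(\tau)\le e^{-a\tau/2}B(T)$ for $\tau\le T$. By \eqref{kint}, $\int_0^\tau e^{-a(\tau-s)/2}k(s)\,ds\lesssim1$. Integrating the last inequality gives $B(T)\le C_1d+C\theta B(T)$. Since $\theta$ is small, we conclude from \eqref{Zmu} that
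\begin{equation}\label{zdecay}
\|z(\tau)\|_Z\le C_1e^{-a\tau/2}\|z(0)\|_{\Sigma_0},\qquad\tau\ge0.
\end{equation}

\smallskip
\noindent{\bf Step 5:} the profile.\\
Taking $z=v_\tau$ in \eqref{zdecay}, we get $\|v(\tau')-v(\tau)\|_Z\le C_1e^{-a\tau/2}$ for $\tau'\ge\tau$. By Bernstein's inequality and Corollary \ref{ptcor},
\[
\big\|\jx^{-2/3}(v(\tau')-v(\tau))\big\|_\infty\le C_1\sum_M\min\big(M^{-2/3},M^{9/8}e^{-a\tau/2}\big)\le C_1e^{-a\tau/6}.
\]
So $v(\tau)$ converges to a continuous function $V$, and \eqref{conv} holds for it. The bound $|v|\le Ca\rho^{a/2}$ passes to $V$. For a test function $f$ we have $D^\al f'=O(\jx^{-2})$, and $v_\tau\to0$ in $Z$. We can therefore pass to the limit in \eqref{veq}, which gives \eqref{profile}.

The limit does not depend on the data. Indeed, let $u_0^0,u_0^1\in\mathcal B_a$ be Schwartz functions. Since $\mathcal B_a$ is convex, it contains $u_0^s=(1-s)u_0^0+su_0^1$ for $0\le s\le1$, and $|\int u_0^s|$ is bounded below. By the standard energy estimate for difference quotients, the solutions $v^s$ are differentiable in $s$. The derivative $\p_sv^s$ solves \eqref{zeq} around $v^s$ with data $u_0^1-u_0^0$. Integrating \eqref{zdecay} in $s$ shows that $\|v^1(\tau)-v^0(\tau)\|_Z\to0$. We call the common limit $V_a$.

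By \eqref{front} and \eqref{trap},
\[
\big|a^{-1}V_a+4\pi S_nG_a\big|\le C\theta+C_*a+C\big(\jx/n\big)^{2/3}.
\]
The function $V_a$ does not depend on $\theta$, $A$ or $n$. We may thus let $a\to0$ and then $\theta\to0$, which forces $n\to\infty$. In view of \eqref{G0} this proves \eqref{limit}. Since $G_0(0)\ne0$, we have $V_a\not\equiv0$ for small $a$.

\smallskip
\noindent{\bf Step 6:} the decay rate.\\
Proposition \ref{amp} with $A=1$ and Corollary \ref{ptcor} give $\|v(\tau)\|_\infty\lesssim ae^{a\tau/2}$. Hence $\|u(t)\|_\infty\lesssim a\lambda^{1+a/2}$, which is the upper bound in \eqref{decay}.

By \eqref{cons} and the Gagliardo-Nirenberg inequality, $u$ is bounded in $H^{\al/2}$. So there is $N_0$ with $\|S_Nu(t)\|_2\ge\frac12\|u_0\|_2$ for all $t$ and all $N\ge N_0$. Take a dyadic $N\in[N_0e^\tau,2N_0e^\tau]$. By \eqref{pt}, $S_Nv$ is $O(a)$ in $L^2(\{\rho>8N\})$. Therefore
\[
\tfrac12e^{(a+1/2)\tau}\|u_0\|_2\le\|S_Nv\|_2\lesssim a+N^{\al/2}\|v\|_\infty.
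\]
This gives the lower bound in \eqref{decay} for large $t$.

Finally, a general $u_0\in\mathcal B_a$ is a limit in $\Sigma$ of Schwartz functions in $\mathcal B_a$. All the constants above are uniform along such a sequence, and the solutions converge in $H^3$ locally uniformly in time \cite{HIKK}. So the estimates pass to the limit. On bounded time intervals the lower bound holds because $u(t)\ne0$ is continuous in $H^3$. This completes the proof. \qed

\section{Appendix: Bilinear multipliers}

The norm $\|\cdot\|_\WW$ is an algebra norm. It is invariant under linear changes of variables and bounded on bounded subsets of $C_0^\infty(\R^2)$. A function of a single linear form has the norm of the corresponding function on $\R$. The second derivative of $|\xi|^\al\chi(\xi)$ has bounded mass uniformly in $\al\in[1,2]$, so
\begin{equation}\label{ker}
\big|(|\xi|^\al\chi)^\vee(y)\big|\lesssim\langle y\rangle^{-2}.
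\end{equation}

\begin{lemma}\label{mult}
\textup{(a)} On functions with spectrum in $|\xi|\lesssim N$, the symbols $\Omega/\eta$ and $\Omega/\xi_2$ act as multipliers of $\WW$ norm $O(N^\al)$.

\textup{(b)} If $q$ is removable at scale $N$, then $\|q/\Omega\|_\WW\lesssim N^{-\al}$.

\textup{(c)} For $n,M\ge1$ there is a measure $\kappa$ with $\int\langle y_1\rangle^{2/3}d|\kappa|\le C_nM^a$ such that
\[
S_n\tilde j(f_M,g)(x)=\int f_M(x-y_1)\,g(x-y_2)\,d\kappa(y_1,y_2).
\]
\end{lemma}

\begin{proof}
(a) By \eqref{Om} and the analogous formula for $\Omega/\xi_2$, each symbol is a combination of averages of functions $|l(\xi_1,\xi_2)|^\al$, where $l$ is a linear form with bounded coefficients. We insert the cutoffs $\chi(l/CN)$ and use \eqref{ker}.

(b) By scaling we may take $N=1$. The function $\Omega=\om(\xi_1)+\om(\xi_2)+\om(-\eta)$ is symmetric in $\xi_1,\xi_2,-\eta$. It is smooth and nonzero off the lines $\xi_1\xi_2\eta=0$, because $\om$ is odd and strictly superadditive on $(0,\infty)$. After a partition of unity we may thus assume that $q$ is supported in $|\eta|\le r_0$, with $r_0$ a small absolute constant. There $q/\eta$ is smooth, and $1/j$ agrees with a function $b\in C_0^\infty(\R^2)$ whose bounds do not depend on $r_0$. Hence
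\[
\frac q\Omega=\frac q\eta\,b\sum_{l\ge0}\big(|\eta|^\al\chi(\eta/r_0)\,b\big)^l.
\]
By \eqref{ker} the ratio of this series has norm $O(r_0)$, so the series converges in $\WW$.

(c) If $M\le16n$ we argue as in (a); by \eqref{ker} the kernels have finite moments of order $2/3$. If $M>16n$, consider the symbol
\[
M^{-a}\chi(\eta/n)\int_0^1\big[\om'(\xi_1-s\eta)-\om'(\xi_1)\big]ds,
\]
localized smoothly to $M/4\le|\xi_1|\le4M$. As a function of $(\xi_1/M,\eta)$ it lies in a bounded subset of $C_0^\infty(\R^2)$ that depends only on $n$. All moments of its kernel are therefore bounded.
\end{proof}

\end{document}
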